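\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\I}{\infty}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Th}{\Theta}
\newcommand{\lec}{\lesssim}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\LR}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}

\begin{document}

\title[Global dynamics for NLKG at large energy]{Global dynamics near sums of ground states for the nonlinear Klein-Gordon equation without an energy restriction}
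\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B40}
\keywords{Klein-Gordon equation, ground state, multi-soliton, soliton resolution, radiation, scattering, blow-up}

\begin{abstract}
For the focusing cubic Klein-Gordon equation in three dimensions, we extend the Nakanishi-Schlag classification to an open set of data of unbounded energy. Every solution near one that resolves into ground states of distinct velocities and a free wave, of any size, either blows up or resolves in the same way. The nine-set theorem holds whenever the energy that is not radiated lies below a threshold, whose optimal value we characterize.
\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of
\begin{equation}\label{NLKG}
\ddot u-\Delta u+u=u^3,\qquad (t,x)\in\R^{1+3},
\end{equation}
with $\vec u=(u,\dot u)$ in $\HH:=H^1\times L^2$. The energy and the momentum
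\[
E(u)=\tfrac12\|\vec u\|_\HH^2-\tfrac14\|u\|_4^4,\qquad P(u)=\LR{\dot u|\na u}
\]
are conserved, and $E_m:=|E^2-|P|^2|^{1/2}\operatorname{sign}(E^2-|P|^2)$ is Lorentz invariant. Let $Q$ be the ground state, that is, the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ \cite{Coff}, and let $J$ be its energy. For $|v|<1$ let $\Lambda_v$ stretch the direction of $v$ by $\ga=(1-|v|^2)^{-1/2}$, and put
\[
Q_v(x):=Q(\Lambda_vx),\qquad \vec Q(v,q):=(Q_v,-v\cdot\na Q_v)(\cdot-q).
\]
We call the solutions $\pm\vec Q(v,q+vt)$ \emph{solitons}. They have $E=\ga J$ and $P=-\ga Jv$.

Below the energy $J$, solutions either blow up or scatter to $0$, by Payne, Sattinger \cite{PS} and Ibrahim, Masmoudi, Nakanishi \cite{IMN}. Nakanishi and Schlag \cite{NSrad,NS} reached $E_m<J+\e^2$ for a small $\e>0$. There a third behavior appears, scattering to a soliton, and the three possibilities in the two time directions give nine sets. Our aim is to dispense with the bound on the total energy.

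Let $S(t)$ be the free Klein-Gordon group on $\HH$, and $S_1(t)$ its first component. We say that $u$ \emph{scatters to $N$ solitons}, $N\ge0$, if there are signs $\si_j$, distinct velocities $v_j$, $C^1$ paths with $\dot q_j(t)\to v_j$, and $\vec u_+\in\HH$, such that
\begin{equation}\label{res}
\Big\|\vec u(t)-\sum_{j=1}^N\si_j\vec Q(v_j,q_j(t))-S(t)\vec u_+\Big\|_\HH\to0\qquad(t\to\I).
\end{equation}
Let $\S_+^N$ be the set of such data, and $\B_+$ the set of data blowing up in positive time. These sets are disjoint. The sets $\S^N_-,\B_-$ refer to negative time. Perturbations are measured by
\begin{equation}\label{star}
\|\vec w\|_*:=\|S_1(t)\vec w\|_{L^2_t(0,\I;L^6_x)}\lec\|\vec w\|_{H^{5/6}\times H^{-1/6}},
\end{equation}
which can be small for waves of large energy.

\begin{thm}\label{thm1}
Let $\vec u(0)\in\B_+\cup\bigcup_{N\ge0}\S_+^N$ and $A,\theta>0$. There is $\de>0$ such that, whenever $\|\vec w\|_\HH\le A$ and $\|\vec w\|_*<\de$, the solution $u'$ with data $\vec u(0)+\vec w$ behaves as follows.
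\begin{enumerate}
\item If $u$ blows up, then so does $u'$.
\item If $u$ scatters to $0$, then so does $u'$.
\item If $u$ scatters to $N\ge1$ solitons, then $u'$ either blows up or scatters to $N'\le N$ solitons. These have the signs and, up to $\theta$, the velocities of $N'$ different solitons of $u$.
\end{enumerate}
In particular $\B_+\cup\bigcup_N\S_+^N$ is open in $\HH$. Near each of its points, $\S_+^N$ is contained in a Lipschitz submanifold of codimension $N$. The set $\B_+\cup\S_+^0$ is open and dense in $\B_+\cup\bigcup_N\S_+^N$.
\end{thm}

Next we describe the part with $N\le1$ intrinsically. Every forward global solution has a \emph{radiation} $\vec u_+$, the weak limit of $S(-t)\vec u(t)$ as $t\to\I$, see Section~\ref{s:rad}. What is left after removing it has the invariant mass
\[
M_+(u):=\Big[\big(E(u)-\tfrac12\|\vec u_+\|_\HH^2\big)^2-|P(u)-P(\vec u_+)|^2\Big]^{1/2}\le E_m(u).
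\]
We set $M_+=0$ on $\B_+$, and define $\vec u_-$ and $M_-$ in the same way. A solution $U$ is \emph{nonradiating} if it exists for all $t\in\R$ and $\vec U_+=\vec U_-=0$. Let
\[
\mu:=\min\big(2J,\ \inf\{E_m(U)\mid U\text{ nonradiating, neither $0$ nor a soliton}\}\big).
\]

\begin{thm}\label{thm2}
One has $J+\e^2\le\mu\le2J$. A forward global solution, whatever its energy, scatters to $0$ or to one soliton if and only if $M_+(u)<\mu$. The data with $M_+<\mu$ and $M_-<\mu$ form an open set, which contains $\{E_m<\mu\}$ and is the disjoint union of the nine nonempty sets
\[
X_+\cap Y_-,\qquad X,Y\in\{\B,\S^0,\S^1\}.
\]
The function $E_m$ is unbounded even on $\S_+^1\cap\S_-^1$. Finally, $\mu$ is optimal: for each $\mu'>\mu$ some data with $E_m<\mu'$ lie outside $\B_+\cup\S^0_+\cup\S_+^1$.
\end{thm}

The statement one would like to have is $\mu=2J$. We do not prove it, and we give no explicit lower bound for $\mu-J$. It amounts to excluding breather-like solutions of mass below $2J$. Already for small time-periodic solutions in one dimension, such questions depend on exponentially small effects \cite{GGSZ}. In the radial class we can exclude these solutions at every energy, provided they keep one sign.

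\begin{thm}\label{thm3}
A radial forward global solution scatters to $0$ or to a positive soliton if and only if $\min(u(t),0)\to0$ in $L^1_{\rm loc}$ as $t\to\I$.
\end{thm}

The closest earlier result beyond \cite{NS} is due to Chen and Jendrej \cite{CJ}. They consider perturbations of well-separated multi-solitons of \eqref{NLKG} that are small in $\HH$. They prove \eqref{res} for the solutions that stay close, and show that these form a Lipschitz manifold of codimension $N$. Theorem~\ref{thm1} treats the solutions that leave, and it allows large radiation. G\'omez and Krieger \cite{GK} obtain effective scattering bounds for radial solutions below and near the ground state. Classifications with large radiation are known for the energy-critical wave equation, near one soliton by Krieger, Nakanishi, Schlag \cite{KNS}, and in the defocusing case with a potential by Jia, Liu, Schlag, Xu \cite{JLSX}. The description of a collapsing multi-soliton as a superposition of one-soliton dynamics was used by Ishizuka and Nakanishi \cite{IN} for the damped equation.

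We use \cite{NS} as an input, in the form of Theorem~A below. The definition of the radiation by a weak limit follows Tao \cite{Tao}. The main point is that an ejected soliton has, in the limit, no incoming radiation. Its mass is therefore exactly $J$, however large the total energy is. The analytic tool is a local decay estimate, proved in Section~\ref{s:lin} by the Birman-Schwinger method, as in \cite[Section~9]{NS}. Related estimates for moving potentials underlie \cite{CJ}. Ours does not require the total variation of the velocities to be small.

We need the following facts on $L_+=-\Delta+1-3Q^2$. It has one negative eigenvalue $-k^2$, which is simple, with eigenfunction $\rho$, and its kernel is spanned by $\na Q$ \cite{Wein}. It has no eigenvalue in $(0,1]$ and no resonance at $1$; see \cite{CHS} for radial functions and \cite{LY} in general.

\section{Radiation and limit solutions}\label{s:rad}

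The free flow obeys the Strichartz estimate \eqref{star} and
\begin{equation}\label{stz}
\|S_1(t)\vec w\|_{L^{5/2}_tL^{20/3}_x}\lec\|\vec w\|_\HH .
\end{equation}
Both follow from the bound in $L^\I_tH^1\cap L^2_tB^{1/6}_{6,2}$, see \cite[Section~4]{IMN}. Put
\[
\om(\vec a,\vec b):=\int(a_1b_2-a_2b_1)\,dx,\qquad \|\vec a\|_W:=\|a_1\|_4+\|\LR{\na}^{-1}a_2\|_4 .
\]
For a bounded sequence in $\HH$, Lions' lemma \cite{Lions} says that
\begin{equation}\label{lions}
\|\vec w_n\|_W\to0\iff\vec w_n(\cdot+x_n)\wto0\ \text{ for all sequences }x_n .
\end{equation}
By weak lower semicontinuity of $\|\cdot\|_*$ it follows that, for bounded sequences,
\begin{equation}\label{starW}
\|\vec w_n\|_*\to0\implies\sup_{t\ge0}\|S(t)\vec w_n\|_W\to0 .
\end{equation}
For fixed $\vec w$, the norm $\|S(t)\vec w\|_*$ decreases to $0$ as $t\to\I$. Suppose that solutions $u_n$ are bounded in $\HH$ on a time interval, and converge weakly at one time. By Arzel\`a-Ascoli and uniqueness they then converge weakly, at every time of the interval, to a solution. We call it a \emph{limit solution}, and we pass to subsequences without comment.

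The first lemma is due to Cazenave \cite{Caz}. We recall its proof.

\begin{lem}\label{l:bd}
If $u$ exists on $[0,\I)$, then $E(u)\ge0$, and $\sup_{t\ge0}\|\vec u(t)\|_\HH$ is bounded in terms of $\|\vec u(0)\|_\HH$.
\end{lem}
\begin{proof}
The function $y=\|u\|_2^2$ satisfies
\begin{equation}\label{ydd}
\ddot y=6\|\dot u\|_2^2+2\|u\|_{H^1}^2-8E .
\end{equation}
If $y>\max(4E,0)$ and $\dot y>0$ at some time, then both inequalities persist and $\ddot y\ge\frac32\dot y^2/y$. So $y^{-1/2}$ is positive, concave and strictly decreasing on a half-line, which is absurd. Hence $y\le\max(y(0),4E)$, and then \eqref{ydd} forces $E\ge0$. The local theory bounds $\vec u$ on an interval $[0,\tau]$. For $t\ge\tau$, testing \eqref{ydd} against a bump function bounds $\int_t^{t+1}\|\vec u\|_\HH^2$. Since $|\p_t\|\vec u\|_\HH^2|\lec\|\vec u\|_\HH^4$, Gronwall's inequality finishes the proof.
\end{proof}

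A \emph{packet} is a free solution $\phi$ whose data have Fourier transforms in $C_0^\I$. It satisfies $\|\vec\phi(t)\|_\I\lec\LR{t}^{-3/2}$, and all its derivatives decay rapidly outside some cone $|x|\le c|t|$ with $c<1$. For a solution $u$ that is bounded in $\HH$,
\begin{equation}\label{pair}
\frac{d}{dt}\om(\vec\phi,\vec u)=\int\phi u^3\,dx=O(\LR{t}^{-3/2}).
\end{equation}
Thus $\vec u_+$ exists for every forward global solution. If \eqref{res} holds, it is the vector appearing there. Solitons are nonradiating.

\begin{lem}\label{l:lim}
Let $u_n$ be solutions on $[s_n,\I)$ with $\vec u_n(s_n)$ bounded. Let $t_n-s_n\to\I$, and let $U$ be a limit solution of $u_n(t_n+\cdot,x_n+\cdot)$. Then $U$ exists on $\R$. If $\|S(t_n-s_n)\vec u_n(s_n)\|_W\to0$, then $\vec U_-=0$. If $u_n=u$ is fixed and $s_n=0$, then $U$ is nonradiating.
\end{lem}
\begin{proof}
The $u_n$ are uniformly bounded by Lemma~\ref{l:bd}. Apply \eqref{pair} to a packet translated to $(t_n,x_n)$, and integrate over $[s_n,t_n-T]$. The boundary term at $s_n$ tends to $0$ by hypothesis. So $|\om(\vec\phi(-T),\vec U(-T))|\lec T^{-1/2}$, and $\vec U_-=0$. For fixed $u$ the hypothesis holds automatically. Integrating over $[t_n+T,\I)$ and using $\|S(t_n)\vec u_+\|_W\to0$ gives $\vec U_+=0$.
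\end{proof}

The following is part of \cite[Theorems 1.1 and 1.2]{NS}. We take $\e^2\le J$.

\begin{thmA}
There is $\e>0$ with the following property. Let $u$ exist on $\R$, have $E_m(u)<J+\e^2$, and scatter to $0$ in neither time direction. Then $E(u)>|P(u)|$, and the Lorentz transform of $u$ with zero momentum scatters to one soliton in each time direction. If $E_m(u)=J$, then $u$ is a soliton.
\end{thmA}

\begin{lem}\label{l:gap}
A nonradiating solution $U\ne0$ has $E>|P|$. It is either a soliton, or it has $E_m\ge J+\e^2$.
\end{lem}
\begin{proof}
First we check that being nonradiating is Lorentz invariant. Let $\chi(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. By \eqref{pair} and integration by parts,
\[
\om(\vec\phi(0),\vec U_+)=\iint\big[\chi\phi U^3-U(\Box+1)(\chi\phi)\big]\,dxdt .
\]
If $t'$ is the time of another Lorentz frame, then $(\chi(t)-\chi(t'))\phi$ is a Schwartz function on $\R^{1+3}$. By the equation, the integral is unchanged when $\chi(t)$ is replaced with $\chi(t')$. Lorentz transforms preserve packets, and they preserve global energy solutions \cite[Section~3]{NS}. So the condition $\vec U_+=0$ is invariant, and so is $\vec U_-=0$.

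If $U$ scattered to $0$ in one direction, then $\|\vec U(t)\|_\HH\to0$ in that direction, and $U=0$. So if $E_m<J+\e^2$, Theorem~A applies. The transformed solution satisfies \eqref{res} with $N=1$ and no radiation. Hence $E_m=J$, and $U$ is a soliton. If $E_m\ge J+\e^2$, then $E>|P|$ because $E\ge0$.
\end{proof}

\begin{lem}\label{l:prof}
Let $u$ be forward global and $t_n\to\I$. Along a subsequence there are finitely many nonzero nonradiating limit solutions $U^j$, and points $x_n^j$ with diverging mutual distances, such that
\[
\Big\|\vec u(t_n)-\sum_j\vec U^j(0,\cdot-x_n^j)\Big\|_W\to0 .
\]
Moreover $\sum_jE(U^j)\le E(u)$ and $\sum_jE_m(U^j)\le M_+(u)\le E_m(u)$.
\end{lem}
\begin{proof}
Extract nonzero weak limits of translates of $\vec u(t_n)-S(t_n)\vec u_+$, one after another. By Lemma~\ref{l:lim} they are data of nonradiating solutions, and by Lemma~\ref{l:gap} each has squared norm at least $2J$. The squared norms add up, so the process stops. By \eqref{lions}, the remainder $\vec r_n$ tends to $0$ in $W$. The forms $E_0:=\frac12\|\cdot\|_\HH^2$ and $P$ decouple, and so does $\|\cdot\|_4^4$. This gives
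\[
(E,P)(u)=(E_0,P)(\vec u_+)+\sum_j(E,P)(U^j)+\lim(E_0,P)(\vec r_n).
\]
Every term on the right lies in the cone $E\ge|P|$, on which the Minkowski length is superadditive.
\end{proof}

\section{Modulation parameters}\label{s:mod}

Fix $N\ge0$, $A>0$ and $v_0<1$. Implicit constants may depend on them. Write $\pi=(v,q)$. Since $\om(\p_{x_i}\vec Q,\cdot)$ is the differential of $P_i$ at $\vec Q$, we have
\begin{equation}\label{nondeg}
\om(\p_{x_i}\vec Q,\p_{x_l}\vec Q)=0,\qquad\om(\p_{x_i}\vec Q,\p_{v_l}\vec Q)=-J\p_{v_l}(\ga v_i).
\end{equation}
The second matrix is definite, so $\om(\p_\pi\vec Q,\p_\pi\vec Q)$ is invertible. Suppose that $\vec u$ is close in $W$ to a sum of $N$ distant solitons. The implicit function theorem gives unique nearby parameters $\pi_j$ such that
\begin{equation}\label{dec}
\vec u=\sum_j\vec R_j+\vec z,\qquad \vec R_j=\si_j\vec Q(\pi_j),\qquad\om(\vec z,\p_\pi\vec R_j)=0 .
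\end{equation}
Along a solution they are $C^1$ in time. Let $z$ and $R_j$ denote the first components, and set
\begin{gather*}
m_j:=(\dot v_j,\dot q_j-v_j),\qquad d:=\min_{i\ne j}|q_i-q_j|,\qquad b:=e^{-d/2},\\
\Th_j:=e^{-|x-q_j|/2},\qquad \ell(t)^2:=\sum_j\|\Th_jz(t)\|_2^2 ,
\end{gather*}
with $b=0$ if $N\le1$. We say that $u$ is \emph{$\de$-trapped} on an interval $I$ if \eqref{dec} holds there with
\[
\|\vec u\|_\HH\le A,\quad|v_j|\le v_0,\quad\|\vec z\|_W\le\de,\quad\|b\|_{L^1(I)}+\|b\|_{L^\I(I)}\le\de .
\]
No smallness of $\vec z$ in $\HH$ is assumed. With $\mathcal A_0$ the generator of $S(t)$, the equation for $\vec z$ is
\begin{equation}\label{zeq}
\p_t\vec z=\mathcal A_0\vec z+\Big(0,\ 3\sum_jR_j^2z+\NN\Big)-\sum_jm_j\cdot\p_\pi\vec R_j .
\end{equation}
Here $\NN$ is $3z^2\sum_jR_j+z^3$ plus terms containing a product $R_iR_j$ with $i\ne j$. We have $|R_j|\lec\Th_j^2$. The first two $\pi$-derivatives of $\vec R_j$ are $O(\Th_j^{3/2})$. In particular $|R_iR_j|\lec b\,\Th_i\Th_j$. By Young's inequality, for any $\eta>0$ we can split
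\begin{equation}\label{split}
\NN=\NN_1+\NN_2,\qquad|\NN_1|\le\eta\sum_jR_j^2|z|,\qquad\|\NN_2\|_2\le C_\eta\|z\|_6^3+Cb .
\end{equation}

Now differentiate the orthogonality conditions in time. Differentiating the soliton equation in $\pi$ shows that the terms linear in $\vec z$ coming from the $j$-th soliton combine into multiples of $\om(\vec z,\p_q\vec R_j)=0$. The matrix multiplying $m$ differs from an invertible one by $O(\de)$. Therefore
\[
|m|\lec\ell^2+\sum_j\int\Th_j|z|^3\,dx+b .
\]
Since $\ell\lec\|z\|_4\le\de$, H\"older's inequality gives the two bounds
\begin{equation}\label{mbd}
|m|\lec\de\ell+b,\qquad|m|\lec\ell^2+\|z\|_6^3+b .
\end{equation}
For small $\de$ we thus have $|\dot q_j|\le v_1:=(1+v_0)/2<1$.

\section{Estimates in the trapped region}

\begin{prop}\label{p:trap}
There is $\de_0>0$ such that the following holds. Let $u$ be $\de$-trapped on $I=[T_0,T_1)$ with $\de\le\de_0$, and put $\kappa=\|\vec z(T_0)\|_*$. Then
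\begin{gather*}
\|z\|_{L^3_t(I;L^6_x)}^3\lec\de^{1/2},\\
\|m\|_{L^1(I)}+\sup_{t\in I}\|\vec z(t)-S(t-T_0)\vec z(T_0)\|_\HH\lec\kappa+\de^{1/2}.
\end{gather*}
If $T_1=\I$, then $S(-t)\vec z(t)$ converges in $\HH$, and $v_j(t)$ and $\dot q_j(t)$ converge to a common limit.
\end{prop}
\begin{proof}
We prove the bounds on compact intervals $[T_0,T]\subset I$. Note that $\kappa\lec1$. Put $Y=\|z\|_{L^{5/2}L^{20/3}}$ and $Z=\|z\|_{L^3L^6}^3$. By H\"older's inequality,
\begin{equation}\label{ZY}
Z\le\|z\|_{L^\I L^4}^{1/2}Y^{5/2}\le\de^{1/2}Y^{5/2}.
\end{equation}
Let $y$ be what remains of $z$ when the contribution of $3\sum R_j^2z$ is removed from the Duhamel formula for \eqref{zeq}. Proposition~\ref{p:LD} below states that
\[
\|\ell\|_{L^2}\lec\sum_j\|\Th_jy\|_{L^2_{t,x}}+\|m\|_{L^2}+\de .
\]
We estimate the four parts of $\Th_jy$ in $L^2_{t,x}$.
\begin{itemize}
\item The free part is $O(\kappa)$.
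\item The part from $\NN_1$ is $O(\eta\|\ell\|_{L^2})$, by Lemma~\ref{l:ker}(i),(iii).
\item The part from $\NN_2$ is $O(C_\eta Z+\de)$, by \eqref{star} and Minkowski's inequality.
\item The modulation part is $O(\|m\|_{L^2})$, because $\|S_1(t)\p_\pi\vec R_j\|_\I\lec\LR{t}^{-3/2}$.
\end{itemize}
Fix $\eta$ small and use \eqref{mbd}. We get
\begin{equation}\label{lm}
\|\ell\|_{L^2}\lec\kappa+Z+\de,\qquad\|m\|_{L^1}\lec\|\ell\|_{L^2}^2+Z+\de .
\end{equation}

The source $3\sum R_j^2z+\NN_1$ has the form $\sum\Th_jF_j$ with $\|F_j\|_{L^2_{t,x}}\lec\|\ell\|_{L^2}$. The other sources in \eqref{zeq} lie in $L^1_t\HH$. We apply Lemma~\ref{l:ker}(ii), \eqref{stz} and the Christ-Kiselev lemma \cite{CK}, which is allowed since $5/2>2$. This gives
\[
Y\lec1+\|\ell\|_{L^2}+\|m\|_{L^1}+Z\lec1+\de Y^5 .
\]
By continuity in $T$ we obtain $Y\lec1$ for small $\de$. The asserted bounds now follow from \eqref{ZY}, \eqref{lm} and Lemma~\ref{l:ker}(ii).

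If $T_1=\I$, the same estimates on the tails of the Duhamel integral show that $S(-t)\vec z(t)$ converges. Hence $\ell(t)\to0$. Also $b(t)\to0$, because $b\in L^1$ and $d$ is Lipschitz. So $m(t)\to0$ by \eqref{mbd}. The velocities converge because $m\in L^1$.
\end{proof}

\section{Ejection from a multi-soliton}

Let $\mathcal F=\{(\si_j,v_j)\}_{j\le N}$ be a family of signs and distinct velocities. Let $u_n$ be solutions on $[T_n,\I)$, where $T_n\to\I$. We say that $(u_n,T_n)$ \emph{has type $\mathcal F$} if
\[
\vec u_n(T_n)=\sum_j\si_j\vec Q(v_j,q_{j,n})+\vec w_n,\qquad q_{j,n}/T_n\to v_j,
\]
with $\vec w_n$ bounded in $\HH$ and $\|\vec w_n\|_*\to0$.

\begin{prop}\label{p:ej}
If $(u_n,T_n)$ has type $\mathcal F$, then one of the following holds along a subsequence.
\begin{enumerate}
\item[(a)] $u_n$ is $\de_n$-trapped on $[T_n,\I)$ with $\de_n\to0$, and its velocities converge to the $v_j$ uniformly in time.
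\item[(b)] For some $T_n''>T_n$, the sequence $(u_n,T_n'')$ has the type of a proper subfamily of $\mathcal F$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{l:bd} the $u_n$ are bounded by some $A$. Fix $\theta>0$ with $|v_i-v_j|\ge4\theta$ for $i\ne j$ and $v_0:=\max|v_j|+\theta<1$. By \eqref{starW} we can decompose $u_n$ as in \eqref{dec} at time $T_n$. The parameters $(v_j^n,q_j^n)$ move by $o(1)$, and $\|\vec z_n(T_n)\|_W+\|\vec z_n(T_n)\|_*\to0$. Fix a small $\de$. Let $[T_n,T_n')$ be the maximal interval on which
\[
\|\vec z_n\|_W<\de,\qquad \Delta_n(t):=\max_j\big(|v_j^n(t)-v_j|+|q_j^n(t)/t-v_j|\big)<\theta .
\]
There $d\ge2\theta t$, so the norms of $b$ tend to $0$ and $u_n$ is $\de$-trapped. Integrating the parameters gives
\begin{equation}\label{drift}
\Delta_n(t)\le o(1)+C\|m^n\|_{L^1(T_n,t)} .
\end{equation}
By Proposition~\ref{p:trap} this is less than $\theta/2$ if $\de$ is small. Hence $\|\vec z_n(T_n')\|_W=\de$ whenever $T_n'<\I$.

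\emph{Step 1: the limit solutions.} Take finite times $t_n\in[T_n,T_n']$ and any points $x_n$. Let $U$ be a limit solution of $u_n(t_n+\cdot,x_n+\cdot)$. We may assume that either $x_n-q_j^n(t_n)$ converges for one $j$ (the near case), or it diverges for every $j$ (the far case).

If $t_n-T_n$ is bounded, then $U$ has the data of a soliton or of $0$ at some finite time. So $U$ is a soliton in the near case, and $U=0$ in the far case.

Suppose $t_n-T_n\to\I$. By \eqref{starW} and Lemma~\ref{l:lim}, $U$ exists on $\R$ and $\vec U_-=0$. The parameters are uniformly Lipschitz, so \eqref{dec} passes to the limit. Thus $U$ is $\de$-trapped on $(-\I,0]$, with one soliton in the near case and none in the far case. Let $\vec Z$ be its remainder. Proposition~\ref{p:trap}, applied backward in time, shows that $\vec Z$ is asymptotic to a free wave. That wave is $S(s)\vec U_-=0$, so
\begin{equation}\label{Z0}
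\|\vec Z(s)\|_\HH\to0\qquad(s\to-\I).
\end{equation}
In the far case this forces $U=0$. In the near case it gives $E_m(U)=J$. By Theorem~A, $U$ then either is a soliton or scatters to $0$ as $s\to\I$. If $T_n'-t_n\to\I$, or $T_n'=\I$, then $U$ is trapped for all times, so it is a soliton.

When $U$ is a soliton, the limit of the translated remainders vanishes, by uniqueness of \eqref{dec}. From \eqref{lions} we conclude that
\begin{equation}\label{small}
\|\vec z_n(t_n)\|_W\to0\quad\text{if $t_n-T_n$ is bounded, or if $T_n'-t_n\to\I$.}
\end{equation}
If $T_n'=\I$ for infinitely many $n$, then (a) follows from \eqref{small}, \eqref{drift} and Proposition~\ref{p:trap}. From now on let $T_n'<\I$. By \eqref{small}, $T_n'-T_n\to\I$.

\emph{Step 2: superposition near the exit time.} Put $x_n^j=q_j^n(T_n')$, and let $U^j$ be the limit solution at $(T_n',x_n^j)$. Since $\|\vec z_n(T_n')\|_W=\de$, not all $U^j$ are solitons. Those that are not scatter to $0$. Define
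\[
\vec r_n(s):=\vec u_n(T_n'+s)-\sum_j\vec U^j(s,\cdot-x_n^j).
\]
All far limits vanish identically, so $\|r_n(s)\|_4\to0$ for each $s$. The convergence is locally uniform, since $r_n$ is bounded in $H^1$ and Lipschitz in $L^2$. On a bounded interval $r_n$ is bounded in $L^{5/2}L^{20/3}$. As in \eqref{ZY}, it therefore tends to $0$ in $L^3L^6$. Since $|x_n^i-x_n^j|\to\I$ for $i\ne j$, the source in the equation for $r_n$ tends to $0$ in $L^1_{\rm loc}L^2$. Hence, for every fixed $L$,
\begin{equation}\label{sup1}
\|\vec r_n(L)-S(2L)\vec r_n(-L)\|_\HH\to0 .
\end{equation}
The parameters at time $T_n'-L$, translated by $x_n^j$, converge to those of $U^j$. So
\begin{equation}\label{sup2}
\limsup_n\|\vec z_n(T_n'-L)-\vec r_n(-L)\|_\HH\le\sum_j\|\vec Z^j(-L)\|_\HH ,
\end{equation}
and the right side tends to $0$ as $L\to\I$, by \eqref{Z0}.

\emph{Step 3: the new type.} Choose $L_n\to\I$ so slowly that $L_n=o(T_n'-T_n)$ and the following hold. The norms on the left of \eqref{sup1} and \eqref{sup2} tend to $0$ with $L=L_n$. For each soliton $U^j$, the sequence $v_j^n(T_n'-L_n)$ tends to its velocity.

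By \eqref{small}, $u_n$ is $o(1)$-trapped on $[T_n,T_n'-L_n]$. Proposition~\ref{p:trap} and \eqref{drift} give
\[
\|\vec z_n(T_n'-L_n)\|_*\to0,\qquad\Delta_n(T_n'-L_n)\to0 .
\]
Consequently $\|\vec r_n(L_n)\|_*\to0$ and $x_n^j/T_n'\to v_j$. Each $U^j$ that is a soliton has sign $\si_j$ and velocity $v_j$. Each of the others satisfies $\|\vec U^j(L_n)\|_*\to0$. This is (b), with $T_n''=T_n'+L_n$.
\end{proof}

In case (a), $u_n$ scatters to $N$ solitons for large $n$, by Proposition~\ref{p:trap}. Case (b) can occur at most $N$ times in succession. So \emph{a sequence of type $\mathcal F$ has a subsequence that scatters to $N'\le N$ solitons, whose signs and velocities converge to a subfamily of $\mathcal F$. If $N'=N$, then {\rm(a)} holds.}

\section{Global dynamics}

\begin{proof}[Proof of Theorem~\ref{thm1}, assertions (1)--(3)]
Let $\vec w_n$ be bounded with $\|\vec w_n\|_*\to0$, and let $u_n$ have data $\vec u(0)+\vec w_n$. It suffices to verify the assertions along a subsequence.

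If infinitely many $u_n$ are forward global, they are uniformly bounded by Lemma~\ref{l:bd}. Their limit solution is $u$, which is then forward global. This proves (1).

Now let $\vec u(0)\in\S_+^N$, and assume that the $u_n$ are forward global. The difference $\vec h_n=\vec u_n-\vec u-S(t)\vec w_n$ vanishes at $t=0$. Its source is bounded in $L^2_x$ by $C\|h_n\|_{H^1}+C\|S_1(t)\vec w_n\|_6$. By Gronwall's inequality, $\vec h_n(T)\to0$ in $\HH$ for each fixed $T$. If $T_n\to\I$ slowly enough, then \eqref{res} gives
\[
\vec u_n(T_n)=\sum_j\si_j\vec Q(v_j,q_j(T_n))+S(T_n)(\vec u_++\vec w_n)+o(1)\quad\text{in }\HH .
\]
So $(u_n,T_n)$ has type $\{(\si_j,v_j)\}$, and (3) follows from the previous section.

For (2) we must also exclude blow-up. Take $T$ large and repeat the Gronwall argument on $[0,T]$, with a continuity argument in place of Lemma~\ref{l:bd}. It shows that $u_n$ exists on $[0,T]$ for large $n$, and that $\vec h_n(T)\to0$. Then $\vec u_n(T)$ is bounded in $\HH$, uniformly in $T$, and small in $\|\cdot\|_*$. By interpolation its free evolution is small in $L^3L^6$. The standard contraction argument in $L^3L^6$ now gives global existence and scattering.
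\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The bounds on $\mu$ follow from Lemma~\ref{l:gap}. On $\S_+^0$ and $\S_+^1$ we have $M_+=0$ and $M_+=J$ respectively.

Conversely, let $u$ be forward global with $M_+(u)<\mu$. Since $\mu\le2J$, Lemma~\ref{l:prof} produces at most one $U^j$. By the definition of $\mu$ it is a soliton, and $\ga J\le E(u)$. Therefore the $W$-distance from $\vec u(t)$ to
\[
\{0\}\cup\{\vec Q(v,q)\mid\ga J\le E(u)\}\cup\{-\vec Q(v,q)\mid\ga J\le E(u)\}
\]
tends to $0$. These three sets are at positive distance from each other, so by continuity $\vec u(t)$ approaches one of them. Hence $u$ is $\de_0$-trapped on some $[T,\I)$, with $N=0$ or $N=1$. Proposition~\ref{p:trap} gives \eqref{res}.

It follows that $\{M_+<\mu\}=\B_+\cup\S_+^0\cup\S_+^1$, which is open by Theorem~\ref{thm1}. It contains $\{E_m<\mu\}$ by Lemma~\ref{l:prof}. The nine sets are nonempty already for $E_m<J+\e^2$, by \cite[Theorem~1.1]{NS}.

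Next fix $A$, and take $g_n$ with $\|g_n\|_{H^1}=A$ and $\|g_n\|_{H^{5/6}}\to0$. The segment $\{(sQ,0)\mid0\le s\le2\}$ lies in $\{E_m\le J\}$. It joins $0\in\S_+^0$ to a point of negative energy, which lies in $\B_+$. By Theorem~\ref{thm1} and compactness, for large $n$ the segment $\{(sQ+g_n,0)\}$ lies in $\B_+\cup\S_+^0\cup\S_+^1$ and joins the open sets $\S_+^0$ and $\B_+$. So it meets $\S_+^1$. The corresponding solution is even in time and has $P=0$ and $E\ge A^2/2-C$. Thus $E_m$ is unbounded on $\S_+^1\cap\S_-^1$.

Finally let $\mu'>\mu$. If $\mu<2J$, there is a nonradiating $U$ with $\mu\le M_+(U)=E_m(U)<\mu'$. If $\mu=2J$, we use the theorem of C\^ote and Mu\~noz \cite{CM}: for any distinct velocities there is a solution satisfying \eqref{res} with $\vec u_+=0$. With two velocities $\pm v$ and $v$ small, it has $M_+=E_m=2\ga J\in(\mu,\mu')$.
\end{proof}

\section{Center-stable graphs}

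We prove the last two assertions of Theorem~\ref{thm1} by an invariant cone argument, in the manner of \cite{BJ}.

The linearization around $Q_v(x-vt)$ has the solutions $e^{\pm\nu t}\vec Y^\pm(x-vt)$, where $\nu=k/\ga$. The first component of $\vec Y^\pm$ is a multiple of $e^{\mp k\ga v\cdot y}\rho(\Lambda_vy)$, which decays exponentially; see also \cite{CM}. Conservation of $\om$ gives $\om(\na\vec Q,\vec Y^\pm)=0$. In the variable $y=x-vt$, the linearized flow conserves
\[
H(\vec\psi)=\|\psi_2+v\cdot\na\psi_1\|_2^2+\LR{L_v\psi_1|\psi_1},
\]
where $L_v$ is $L_+$ written in the variable $\Lambda_vy$. This form is a compact perturbation of a coercive one. It has index one, and its kernel is spanned by $\na\vec Q$. Up to sign, its polarization is $\om$ composed with the generator. Hence $H(\vec Y^\pm)=0$. Because the index is one, $H$ cannot vanish on the plane spanned by $\vec Y^\pm$. So we may normalize $\om(\vec Y^+,\vec Y^-)=1$.

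On the invariant symplectic complement of this plane, $H$ is nonnegative, and it is coercive modulo its kernel. The component along the kernel therefore has bounded time derivative. Thus every linearized solution satisfies, for $t\ge0$,
\begin{equation}\label{lin}
\big\|\vec\psi(t)-e^{\nu t}\om(\vec\psi(0),\vec Y^-)\vec Y^+(\cdot-vt)\big\|_\HH\lec\LR{t}\|\vec\psi(0)\|_\HH .
\end{equation}

Let $u$ satisfy \eqref{res} with $N\ge1$, and let $\vec Y_j^\pm,\nu_j$ correspond to $v_j$. For given centers $q_j$ put $\la_j(\vec\psi)=\om(\vec\psi,\vec Y_j^-(\cdot-q_j))$. Set $C_1=2\sum_j\|\vec Y_j^+\|_\HH$ and $\vartheta=1/(4C_1)$.

\begin{lem}\label{l:cone}
For all large $T$, any two solutions $u',u''$ which scatter to $N$ solitons and are within $1/T$ of $u$ at time $T$ satisfy
\[
|\la(\vec u'(T)-\vec u''(T))|\le2\vartheta\|\vec u'(T)-\vec u''(T)\|_\HH ,
\]
where $\la$ is formed with the centers $q_j(T)$ of $u$.
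\end{lem}
\begin{proof}
Otherwise there are counterexamples $u_n',u_n''$ at times $T_n\to\I$. Both sequences have the type of $u$ and scatter to $N$ solitons, so both satisfy Proposition~\ref{p:ej}(a). Let $\psi=u_n'-u_n''$, and let $\la(t)$ be $\la(\vec\psi(t))$ formed with the centers $q_j^n(t)$ of $u_n'$. For large $n$, the cone condition
\begin{equation}\label{cone}
|\la(t)|\ge\vartheta\|\vec\psi(t)\|_\HH>0
\end{equation}
holds at $t=T_n$. Moreover $(\Box+1)\psi=V\psi$ with $V=u_n'^2+u_n'u_n''+u_n''^2$.

Fix $L$ large, then $\eta$ small, then $n$ large. Suppose $\|\vec\psi(t)\|_\HH\le\eta$. Then $\|\vec\psi\|_\HH\le C_L\eta$ on $[t,t+L]$. By Proposition~\ref{p:trap}, on this interval $V$ differs from
\[
3\sum_jQ_{v_j}^2\big(x-q_j^n(t)-(s-t)v_j\big)
\]
by at most $C_L\eta+o(1)$ in $L^1_sL^3_x$. Cut $\vec\psi(t)$ into one piece around each center and a remaining piece, at a spatial scale comparable to $d$. By finite propagation speed, each piece sees one potential or none, up to $o(1)$. So \eqref{lin} and Gronwall's inequality yield
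\[
\Big\|\vec\psi(t+L)-\sum_je^{\nu_jL}\la_j(t)\vec Y_j^+(\cdot-q_j^n(t+L))\Big\|_\HH\le CL\|\vec\psi(t)\|_\HH ,
\]
with $C$ independent of $L$. Under \eqref{cone} the right side is a small fraction of $|(e^{\nu_jL}\la_j(t))_j|$, because $L$ is large. Hence \eqref{cone} holds at $t+L$, and $|\la(t+L)|\ge2|\la(t)|$.

Iterating, we reach a time $t_n$ at which \eqref{cone} holds and $\eta<\|\vec\psi(t_n)\|_\HH\le C_L\eta$. Translate by $q_j^n(t_n)$. By (a), $\vec u_n'(t_n)$ converges weakly to $\si_j\vec Q(v_j,0)$. The weak limit of $\vec u_n''(t_n)$ is within $C_L\eta$ of it. By (a) again, this limit is $\si_j\vec Q(v_j,a_j)$ with $|a_j|\lec C_L\eta$. Since $\om(\na\vec Q,\vec Y_j^-)=0$, we obtain
\[
\vartheta\eta\le\limsup|\la(t_n)|\lec(C_L\eta)^2 .
\]
This is false for small $\eta$.
\end{proof}

For large $T$ the map $\la:\HH\to\R^N$ has a right inverse $\Xi$ of norm at most $C_1$. By Lemma~\ref{l:cone}, the differences considered there satisfy $\|\vec\psi\|_\HH\le2\|\vec\psi-\Xi\la\vec\psi\|_\HH$. So near $\vec u(T)$ the set $\S_+^N$ is the graph of a Lipschitz map from a subset of $\ker\la$ to $\R^N$. This map extends to a Lipschitz map on all of $\ker\la$. The time $T$ flow is a local $C^1$ diffeomorphism, so $\S_+^N$ lies in a Lipschitz submanifold of codimension $N$ near $\vec u(0)$.

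In particular, for $N\ge1$ each point of $\S_+^N$ is a limit of points outside $\S_+^N$. By assertion (3), these lie in $\B_+$ or in some $\S_+^{N'}$ with $N'<N$. Induction on $N$ proves the density statement. The proof of Theorem~\ref{thm1} is complete.

\section{Solutions of one sign}

We exchange the roles of $t$ and $r=|x|$, a familiar device in the study of breathers, cf.\ \cite{GGSZ}. Positivity forces the tail of the solution to decay as fast as a static one, and no oscillating tail can do so.

\begin{prop}\label{p:pos}
A radial solution $U\ge0$ that exists for all $t\in\R$ is $0$ or $Q$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:bd}, $U$ is bounded in $\HH$. The function $f=rU$ solves $f_{rr}=f_{tt}+f-U^2f$ on $r>0$. It is bounded in $H^1(0,\I)$ and Lipschitz in time with values in $L^2$. So $f$ is bounded and uniformly $\frac12$-H\"older in $t$, and $U^2\lec r^{-2}$. For functions of $t$ write $[g]:=\sup_s\int_s^{s+1}|g|\,dt$.

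Let $0<a<1$ and $\varphi(t)=1/\cosh(at)$, so that $\ddot\varphi\ge-a^2\varphi$. Since $f\ge0$, the bounded function $F(r)=\int\varphi(t-s)f(t,r)\,dt$ satisfies $F''\ge(1-a^2-Cr^{-2})F$. By the maximum principle, uniformly in $s$,
\begin{equation}\label{fdec}
[f(\cdot,r)]\le C_\beta e^{-\beta r}\qquad\text{for every }\beta<1 .
\end{equation}
H\"older continuity gives $\sup_tf\lec[f]^{1/3}\lec e^{-r/4}$.

Fix $h\in\R$ and let $\psi=f(t+h,r)-f(t,r)$. Then
\[
\psi_{rr}-\psi_{tt}-\psi=-V\psi,\qquad|V|\lec r^{-2}e^{-r/2}.
\]
Let $\Gamma(r)$ be convolution in $t$ with $\frac12I_0(\sqrt{r^2-t^2})1_{|t|<r}$. This is the fundamental solution of the left side for evolution in $r$. It is positive and has mass $\sinh r$. By \eqref{fdec}, the integral
\[
\psi_1(r):=-\int_r^\I\Gamma(r'-r)(V\psi)(r')\,dr'
\]
converges, and $[\psi_1]\lec e^{-5r/4}$ for $r\ge1$. The difference $\psi_0=\psi-\psi_1$ solves $\p_r^2\psi_0=(1+\p_t^2)\psi_0$, and it obeys \eqref{fdec} for $r\ge1$.

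Let $\hat\chi\in C_0^\I(\R\setminus\{0\})$ and $\Psi=\chi*_t\psi_0$. The equation gives
\[
\Psi(r)=2\cosh\big(s\sqrt{1+\p_t^2}\big)\Psi(r+s)-\Psi(r+2s).
\]
Near the support of $\hat\chi$ we have $\operatorname{Re}\sqrt{1-\tau^2}\le\beta'<1$. Cut off smoothly to this neighborhood, the multiplier has a kernel of $L^1$ norm $O(\LR{s}^2e^{\beta's})$. Take $\beta>\beta'$ in \eqref{fdec} and let $s\to\I$. We get $\Psi=0$. So the time spectrum of $\psi_0$ is contained in $\{0\}$. Since $[\psi_0]<\I$, it is independent of $t$, and therefore $\psi_0=ce^{-r}$.

The time average of $\psi$ vanishes, so $|c|e^{-r}\lec e^{-5r/4}$ and $c=0$. Thus $\psi=\psi_1$, and
\[
e^r[\psi(r)]\le\int_r^\I\|V(\cdot,r')\|_\I\,e^{r'}[\psi(r')]\,dr' .
\]
Gronwall's inequality from $r=\I$ gives $\psi=0$. As $h$ was arbitrary, $U$ is static, and so it is $0$ or $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
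Necessity is clear from \eqref{res}. For sufficiency, apply Lemma~\ref{l:prof}. Since $u$ is radial and bounded in $\HH$, we have $|u(t,x)|\lec1/|x|$. So there is at most one $U^j$, and we may take $x_n^j=0$. It is radial and nonnegative, hence equal to $Q$ by Proposition~\ref{p:pos}. Thus the $W$-distance from $\vec u(t)$ to $\{0,(Q,0)\}$ tends to $0$. We conclude by Proposition~\ref{p:trap}, as in the proof of Theorem~\ref{thm2}.
\end{proof}

\section{Linearized local decay}\label{s:lin}

It remains to prove the estimates used in Proposition~\ref{p:trap}. The retarded fundamental solution of $\Box+1$ is
\begin{equation}\label{K}
K(t,x)=\frac{\de(t-|x|)}{4\pi|x|}-\frac{1_{|x|<t}}{4\pi}\,\frac{J_1(\sqrt{t^2-|x|^2})}{\sqrt{t^2-|x|^2}},
\end{equation}
where the Bessel function satisfies $|J_1(s)/s|\lec\LR{s}^{-3/2}$. We also write $K(t)=\LR{\na}^{-1}\sin(t\LR{\na})$, and $*$ denotes convolution in space-time.

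\subsection{Free estimates along timelike paths}

\begin{lem}\label{l:ker}
Let $q_j$ be paths on an interval $I$ with $|\dot q_j|\le v_1<1$, and let $F$ be supported in $I\times\R^3$. Then:
\begin{enumerate}
\item[(i)] $\Th_j(t)K(t-s)\Th_j(s)$ and $\Th_j(t)\dot K(t-s)\Th_j(s)$ have norm $O(\LR{t-s}^{-3/2})$ on $L^2_x$.
\item[(ii)] $\|\int S(-s)(0,\Th_jF(s))\,ds\|_\HH\lec\|F\|_{L^2_{t,x}}$.
\item[(iii)] If $|q_i-q_j|\ge D\ge1$ on $I$, then $\|\Th_iK*(\Th_jF)\|_{L^2(I\times\R^3)}\lec D^{-1/2}\|F\|_{L^2_{t,x}}$.
\end{enumerate}
\end{lem}
\begin{proof}
The operators $K(t)$ and $\dot K(t)$ are uniformly bounded on $L^2$. Restricting each weight to the ball of radius $(1-v_1)|t-s|/4$ around its center costs an exponentially small error. After that, the kernels are evaluated only where $|x-y|\le\frac{1+v_1}2|t-s|$. There, for $|t-s|\ge1$, they are $O(|t-s|^{-3/2})$ by \eqref{K}. This proves (i).

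The square of the left side of (ii) equals
\[
\iint\LR{\dot K(t-s)\Th_jF(s)\,|\,\Th_jF(t)}\,dsdt ,
\]
so (ii) follows from (i).

For (iii) we use Schur's test. Fix $(t,x)$ and $\xi\in\R^3$, and integrate $|K|(t-s,x-y)$ along the path $y=q_j(s)+\xi$. Put $g(s)=t-s-|x-y|$ and $a=|x-q_j(t)-\xi|=-g(t)$. Then $1-v_1\le-\dot g\le2$, and hence $t-s\ge(g+a)/2$. The integral is therefore at most a constant times
\[
a^{-1}+\int_0^\I\big(g(g+a)\big)^{-3/4}dg\lec a^{-1}+a^{-1/2}.
\]
Integrating against $e^{-|\xi|/2}d\xi$ gives $O(\LR{x-q_j(t)}^{-1/2})$. Multiplying by $\Th_i(t,x)$ gives $O(D^{-1/2})$. The other half of the test is the same, with time reversed.
\end{proof}

\subsection{One soliton with constant velocity}

Define the $\R^3$-valued functions $g_v=\p_vQ_v$ and $h_v=\na Q_v+2(v\cdot\na)g_v$. Integration by parts shows that
\begin{equation}\label{omgh}
\om(\vec z,\p_v\vec Q(v,0))=-\LR{z_1|h_v}-\LR{z_2+v\cdot\na z_1|g_v}.
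\end{equation}
For a single path $(v(t),q(t))$, let $R,\Th,g,h$ be the corresponding functions centered at $q(t)$. Put
\[
B\zeta:=\Th\,K*(3R^2\Th^{-1}\zeta),\qquad\Pi\zeta:=\LR{\zeta|h/\Th}+\p_t\LR{\zeta|g/\Th}.
\]

\begin{lem}\label{l:const}
If $v$ is constant, $|v|\le v_0$ and $\dot q=v$, then for all $\zeta\in L^2(\R^{1+3})$
\[
\|\zeta\|_{L^2_{t,x}}\lec\|\zeta-B\zeta\|_{L^2_{t,x}}+\|\Pi\zeta\|_{H^{-1}(\R)} .
\]
\end{lem}
\begin{proof}
In the variable $y=x-q(t)$, the operator $B$ is a convolution in $t$. Its kernel is integrable by Lemma~\ref{l:ker}(i). By Lorentz invariance of $K$,
\[
\int e^{-i\tau t}K(t,y+vt)\,dt=\ga\,e^{-i\ga^2\tau v\cdot y}\,\frac{e^{-\sqrt{1-(\ga\tau-i0)^2}\,|\Lambda_vy|}}{4\pi|\Lambda_vy|}.
\]
Change variables to $\Lambda_vy$ and conjugate by the weight and the phase $e^{i\ga^2\tau v\cdot y}$. The symbol $B_v(\tau)$ then becomes
\[
\big(-\Delta+1-(\ga\tau-i0)^2\big)^{-1}3Q^2 .
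\]
So $B_v(\tau)$ is Hilbert-Schmidt and norm continuous in $(v,\tau)$. Its norm tends to $0$ as $|\tau|\to\I$, uniformly in $v$, by the high energy resolvent bound \cite{Agmon}.

A null vector of $1-B_v(\tau)$ yields an eigenfunction or a resonance of $L_+$ at the energy $\ga^2\tau^2$. There is none in $(0,1]$, by \cite{CHS,LY}. There is none above $1$, by the Agmon-Kato theory \cite{Agmon}. At $\tau=0$ the null vectors are $\zeta=\Th\,a\cdot\na Q_v$ with $a\in\R^3+i\R^3$. For these, \eqref{omgh} and \eqref{nondeg} give $\LR{\zeta|h/\Th}\ne0$ unless $a=0$. Therefore the map
\[
\zeta\mapsto\big((1-B_v(\tau))\zeta,\ \LR{\tau}^{-1}\textstyle\int\zeta\,(h+i\tau g)/\Th\,dy\big)
\]
is injective for each $(v,\tau)$. Since $B_v(\tau)$ is compact, the map is bounded below. The lower bound is uniform, by continuity and the decay in $\tau$. Plancherel's theorem concludes the proof.
\end{proof}

The estimate is not causal, which is why the unstable mode does not appear in it. That mode enters only through the ends of the time interval, where the trapping assumption controls it.

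\subsection{Several slowly modulated solitons}

\begin{prop}\label{p:LD}
Let $u$ be $\de$-trapped on a compact interval $I$, with $\de$ small, and put $y=z-\sum_iK*(1_I3R_i^2z)$. Then, with all norms taken over $I$,
\[
\|\ell\|_{L^2}\lec\sum_j\|\Th_jy\|_{L^2_{t,x}}+\|m\|_{L^2}+\de .
\]
\end{prop}
\begin{proof}
Fix $j$. Let $B$ and $\Pi$ be formed with the path $\pi_j$, and let $\zeta=1_I\Th_jz$. Since $d\ge2|\log\de|$, Lemma~\ref{l:ker}(iii) shows that $f:=\zeta-B\zeta$ satisfies
\begin{equation}\label{fbd}
\|f\|_{L^2(I\times\R^3)}\lec\|\Th_jy\|_{L^2_{t,x}}+|\log\de|^{-1/2}\|\ell\|_{L^2}.
\end{equation}
By \eqref{zeq}, $\p_t\LR{z|g}=\LR{z_2+v_j\cdot\na z|g}+O(|m|)$. So \eqref{dec} and \eqref{omgh} give
\begin{equation}\label{Pibd}
|\Pi\zeta|\lec|m|\quad\text{on }I .
\end{equation}

Take $0\le\chi\in C_0^\I(-1,1)$ with $\sum_{n\in\mathbb Z}\chi(t-n)^2=1$. Put $\chi_n(t)=\chi(t/L-n)$, where $L$ is large and $L^2\de\le1$. Suppose that $[(n-1)L,(n+1)L]\subset I$. Let $\bar B,\bar\Pi$ be formed with the constant velocity path that has the parameters $\pi_j(nL)$ at time $nL$. By \eqref{mbd}, $|m|\lec\de$. So the two paths differ by $O(L^2\de)$ on the support of $\chi_n$. There, the functions $\Th$ and $R^2/\Th$ of the two paths differ by $O(L^2\de\,\Th)$.

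For $t$ in the support of $\chi_n$ we write
\[
(1-\bar B)\chi_n\zeta=\chi_nf+[\chi_n,B]\zeta+(B-\bar B)\chi_n\zeta .
\]
For other $t$ the left side is just $-\bar B\chi_n\zeta$. In both cases Lemma~\ref{l:ker}(i) gives
\[
\|(1-\bar B)\chi_n\zeta(t)\|_2\lec\chi_n(t)\|f(t)\|_2+\int_I\frac{|\chi_n(t)-\chi_n(s)|+L^2\de\,\chi_n(s)}{\LR{t-s}^{3/2}}\,\ell(s)\,ds .
\]
Similarly, by \eqref{Pibd},
\[
\|\bar\Pi\chi_n\zeta\|_{H^{-1}}\lec\|\chi_nm\|_{L^2}+\|\dot\chi_n\ell\|_{L^2}+L^2\de\|\chi_n\ell\|_{L^2}.
\]

Apply Lemma~\ref{l:const} to $\chi_n\zeta$, and take the $\ell^2$ norm in $n$. We have
\[
\Big(\sum_n|\chi_n(t)-\chi_n(s)|^2\Big)^{1/2}\lec\min(1,|t-s|/L),
\]
and the integral of $\LR{s}^{-3/2}\min(1,|s|/L)$ is $O(L^{-1/2})$. The number of windows that meet $I$ without being contained in it is bounded. Each contributes $O(L^{1/2}\de)$, because $\ell\lec\de$. By Minkowski's and Young's inequalities,
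\[
\|\zeta\|_{L^2_{t,x}}\lec\|f\|_{L^2(I\times\R^3)}+\|m\|_{L^2}+(L^{-1/2}+L^2\de)\|\ell\|_{L^2}+L^{1/2}\de ,
\]
with a constant independent of $L$. Sum over $j$ and insert \eqref{fbd}. Choosing first $L$ large and then $\de$ small absorbs $\|\ell\|_{L^2}$ into the left side.
\end{proof}

\end{document}
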